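\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\im}{\sqrt{-1}\,}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\imm}{Im}

\title[Convergence of the pluriclosed flow]{Torus foliations and the convergence of the pluriclosed flow to Bismut Hermitian Einstein metrics}
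\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the pluriclosed flow exists for all time on a compact Bismut Hermitian Einstein threefold with even first Betti number, and that the Bismut Hermitian Einstein metric attracts its whole Aeppli class, up to automorphisms. This answers a question of Garcia-Fernandez, Jordan and Streets for these threefolds, and in particular for those with finite fundamental group. In arbitrary dimension, we show that the convergence follows from the Streets--Tian existence conjecture, and we prove that conjecture on a large class of torus bundles.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric $\omega$ on a compact complex manifold $M$ is {\em pluriclosed} if $\p\bp\omega=0$. It is {\em Bismut Hermitian Einstein} if, in addition, the Ricci form $\Ric^B(\omega)$ of its Bismut connection vanishes. These metrics are the counterpart, in the presence of torsion, of Ricci-flat K\"ahler metrics, and their existence forces $c_1(M)=0$ in $H^2(M,\R)$. They are stationary for the {\em pluriclosed flow} of Streets and Tian \cite{ST10},
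\[
\frac{\p}{\p t}\omega=-\left(\Ric^B(\omega)\right)^{1,1},\qquad \omega(0)=\omega_0 .
\]
The flow moves the class of $\omega$ in the {\em Aeppli cohomology} $H^{1,1}_A(M)=\ker\p\bp/(\operatorname{im}\p+\operatorname{im}\bp)$ in the direction of $-c_1(M)$. It is conjectured \cite[Conjecture 5.2]{ST13} that the solution exists as long as this class contains a metric. When $c_1(M)=0$ the class is constant, so every solution should be {\em immortal}, that is, defined on $[0,\infty)$.

With Cao's theorem on the K\"ahler--Ricci flow in mind, Garcia-Fernandez, Jordan and Streets asked in the introduction of \cite{GJS}: {\em if a Bismut Hermitian Einstein metric exists, does the flow always converge to it?} They proved that it does when the metric is Bismut flat and $\omega_0$ has the same torsion class. Barbaro \cite{Ba} removed the condition on the class when the fundamental group is finite, and Lauret \cite{Lau} treated compact Lie groups which are not semisimple. Long-time existence is also known on some quotients of Lie groups and some torus bundles over nonpositively curved K\"ahler manifolds \cite{FSV}, and Streets \cite{S26} has recently proved the existence conjecture on all K\"ahler manifolds.

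Non-K\"ahler Bismut Hermitian Einstein threefolds which are not Bismut flat are now known. There are infinitely many on $S^3\times S^3$, by work of Apostolov, Lahdili and Lee \cite{ALL} and of Podest\`a and Raffero \cite{PR}. The argument of \cite{GJS} uses the vanishing of the whole curvature tensor and does not apply to them. To our knowledge, only small perturbations of such metrics have been treated \cite{Lee}. Our main result is the following.

\begin{theo*}[Theorem \ref{th:main}]
Let $M$ be a compact complex threefold with even first Betti number, and let $\hat\omega$ be a Bismut Hermitian Einstein metric on it. Then the pluriclosed flow is immortal for every pluriclosed initial metric $\omega_0$. If $\omega_0$ lies in the Aeppli class of $\hat\omega$, the flow converges smoothly to $\Phi^*\hat\omega$ for some $\Phi\in\Aut_0(M)$. If $b_1(M)=b_2(M)=0$, then for every $\omega_0$ it converges to a positive multiple of such a metric.
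\end{theo*}

When $M$ admits a K\"ahler metric, the existence statement is Streets' theorem. We use \cite{S26} in that case only.

We start from the idea of \cite{Ba}. There a Bismut flat manifold is viewed as a torus bundle, and its Aeppli cohomology is computed by Chern--Weil theory: the curvature forms are exact on the total space, and the Aeppli classes which remain correspond to quadratic relations among them. By a theorem of Apostolov, Barbaro, Lee and Streets \cite{ABLS}, a non-K\"ahler Bismut Hermitian Einstein threefold carries a foliation which behaves like a torus bundle over a K\"ahler surface. We extend the computation to such foliations and use both of its ingredients analytically. The exactness of the curvature forms bounds their potentials along the flow. The quadratic relation and the Hodge index theorem show that a combination of them is a big class. We then prove that a finite-time singularity would produce a positive $\p\bp$-closed current which these two facts exclude.

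The convergence is a separate result, valid in any dimension and without symmetry.

\begin{theo*}[Theorem \ref{th:conv}]
Let $\hat\omega$ be a Bismut Hermitian Einstein metric on a compact complex manifold $M$. If all solutions of the pluriclosed flow in the Aeppli class of $\hat\omega$ are immortal, then each of them converges smoothly to $\Phi^*\hat\omega$ for some $\Phi\in\Aut_0(M)$.
\end{theo*}

Thus, within an Aeppli class, the question of \cite{GJS} reduces to the Streets--Tian conjecture. We verify the latter in the following setting, with no assumption on the curvature of the base.

\begin{theo*}[Theorem \ref{th:bundle} and Example \ref{ex:bundle}]
Let $M$ be a holomorphic principal torus bundle over a compact K\"ahler manifold $N$. Suppose that the sum of $-c_1(N)$ and a real combination of the characteristic classes is a K\"ahler class. Then every solution of the pluriclosed flow on $M$ is immortal.
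\end{theo*}

We do not settle the question in full generality. Long-time existence remains open for general Bismut Hermitian Einstein manifolds of dimension at least four, and for threefolds with odd $b_1$, where the quadratic relation only gives a class of square zero.

\medskip

Section \ref{sec:fol} recalls the foliations we work with, and Section \ref{sec:coh} contains the cohomological computation. In Section \ref{sec:forms} we derive the evolution equations and prove the result on torus bundles. Section \ref{sec:exist} deals with long-time existence on threefolds, and Section \ref{sec:stab} with convergence. All manifolds are connected, of complex dimension $n\geq2$.

\section{Torus foliations on Bismut Hermitian Einstein manifolds}\label{sec:fol}

The following notion corresponds to the central foliations of Ishida and Kasuya \cite{IK}.

\begin{defi}
A {\em torus foliation} of rank $r$ on a compact complex manifold $M$ is given by commuting, pointwise independent holomorphic vector fields $Z_1,\dots,Z_r$ whose real and imaginary parts generate a relatively compact subgroup of $\Aut(M)$. The closure of this subgroup is a real torus $\TT$.
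\end{defi}

A form is {\em basic} if it is $\TT$-invariant and its contractions with all $Z_a$ and $\bar Z_a$ vanish. We write $H^\bullet_B$ for the cohomology of basic forms. A {\em transverse K\"ahler form} is a closed basic $(1,1)$-form $\chi\geq0$ whose kernel is exactly the tangent space of the leaves. A {\em connection} consists of invariant $(1,0)$-forms $\theta^a$ with $\theta^a(Z_b)=\delta^a_b$. Its curvature forms $F^a=d\theta^a$ are basic, and the connection is {\em of type $(1,1)$} if they are, that is, if $\p\theta^a=0$.

For a basic form $\beta$ of top transverse degree we put
\[
\int_B\beta:=\int_M\beta\wedge\bigwedge_a\im\theta^a\wedge\bar\theta^a .
\]
This vanishes on differentials of basic forms, so the foliation is homologically orientable. If there is a transverse K\"ahler form, then by El Kacimi-Alaoui \cite{EK} the basic forms have the Hodge theory of a compact K\"ahler manifold. We shall use the Hodge decomposition, the $\p\bp$-lemma and the Hodge index theorem.

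Principal torus bundles over K\"ahler manifolds are the first examples. The following result provides others, whose leaves need not be closed.

\begin{theo}[\cite{ABLS}]\label{th:ABLS}
A compact complex threefold with a non-K\"ahler Bismut Hermitian Einstein metric has a torus foliation of rank one, with a connection of type $(1,1)$ and a transverse K\"ahler form.
\end{theo}

Here the leaves are spanned by two Bismut-parallel holomorphic Killing fields, the connection is dual to them, and the transverse K\"ahler form is conformal to the transverse part of the metric.

\section{Cohomology of torus foliations}\label{sec:coh}

In this section $M$ has a torus foliation with a connection of type $(1,1)$ and a transverse K\"ahler form $\chi$. For a real $\p\bp$-closed $(1,1)$-form $\gamma$, with average $\gamma^\TT$ over $\TT$, we set
\[
q(\gamma)_{a\bar b}:=-\im\gamma^\TT(Z_a,\bar Z_b).
\]
The next statement extends the computation made in \cite{Ba} for semisimple Lie groups.

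\begin{theo}\label{th:aeppli}
The Hermitian matrix $q(\gamma)$ is constant and depends only on the Aeppli class of $\gamma$. The matrices which occur are exactly those satisfying
\begin{equation}\label{eq:quad}
\sum_{a,b}q_{a\bar b}\,[F^a\wedge\bar F^b]=0\quad\text{in }H^4_B .
\end{equation}
If $b_1(M)=b_2(M)=0$, then $q$ is injective on $H^{1,1}_A(M,\R)$.
\end{theo}

\begin{proof}
On invariant forms, the contractions with $Z_a$ and $\bar Z_a$ anticommute with $\p$ and $\bp$. Hence the entries of $q(\gamma)$ are pluriharmonic, so constant, and they vanish if $\gamma$ is Aeppli-exact.

Let $\gamma$ be invariant, and write
\[
\gamma=\im\sum q_{a\bar b}\,\theta^a\wedge\bar\theta^b+2\re\sum\alpha_a\wedge\bar\theta^a+\gamma_B,
\]
with $\alpha_a$ and $\gamma_B$ basic. The forms $\p\bp(\theta^a\wedge\bar\theta^b)=F^a\wedge\bar F^b$ are basic, so contracting $\p\bp\gamma=0$ with $\bar Z_a$ gives $\p\bp\alpha_a=0$. By basic Hodge theory, $\alpha_a=\p f_a+\beta_a$ with $f_a$ basic and $\beta_a$ basic and closed. We have $\p f_a\wedge\bar\theta^a=\p(f_a\bar\theta^a)-f_a\bar F^a$. Thus, changing $\gamma_B$ but not the Aeppli class of $\gamma$, we may assume $\alpha_a=\beta_a$. Since $\beta_a\wedge\bar\theta^a$ is $\bp$-closed, the equation $\p\bp\gamma=0$ becomes
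\[
\sum q_{a\bar b}\,F^a\wedge\bar F^b=\im\p\bp\gamma_B .
\]
By the basic $\p\bp$-lemma, this has a solution $\gamma_B$ if and only if \eqref{eq:quad} holds.

For the last claim, we first show that every Aeppli class has an invariant representative. The Lie derivative along $\bar Z_a$ equals $\bp\iota_{\bar Z_a}+\iota_{\bar Z_a}\bp$, so it acts trivially on Dolbeault cohomology. The weights of $\TT$ on this space therefore vanish on the real and imaginary parts of the $Z_a$, and by density they are zero. So the inclusion of invariant forms is an isomorphism in Dolbeault and conjugate Dolbeault cohomology. By Stelzig's theorem \cite{Ste}, it is then an isomorphism in Aeppli cohomology.

Now let $\gamma$ be invariant with $q(\gamma)=0$. The $\beta_a$ vanish because $b_1(M)=0$, so we may take $\gamma$ basic. By the basic $\p\bp$-lemma we may also take it closed. It is then exact because $b_2(M)=0$, hence Aeppli-exact.
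\end{proof}

In dimension three the relation \eqref{eq:quad} yields positivity. The duality argument below is Lamari's \cite{La}, applied to basic forms.

\begin{cor}\label{cor:big}
Suppose that $M$ is a threefold with even $b_1$ which admits a pluriclosed metric but no K\"ahler metric, and that $r=1$. Then there are a real combination $\kappa$ of $\re F$ and $\imm F$ and a $\TT$-invariant distribution $\varphi$ such that $\kappa+\im\p\bp\varphi\geq\chi$.
\end{cor}

\begin{proof}
An invariant closed real $1$-form is $\re(c\theta)$ plus a basic form, with $c\in\C$. Hence $b_1(M)=\dim H^1_B+d$, where $d$ is the dimension of the space of real linear relations between $[\re F]$ and $[\imm F]$ in $H^2_B$. Since $\dim H^1_B$ is even, so is $d$. If $d=2$, we could add $\p f$ to $\theta$ to make it closed, and $\chi+\im\theta\wedge\bar\theta$ would be K\"ahler. Thus the two classes span a plane.

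A pluriclosed metric has $q>0$, so \eqref{eq:quad} gives $[\re F]^2+[\imm F]^2=0$. The intersection form on $H^{1,1}_B(\R)$ is Lorentzian and cannot vanish identically on a plane. So the plane contains $\kappa$ with $\kappa^2>0$ and $\kappa\cdot\chi>0$. After scaling $\kappa$, the same inequalities hold for $\kappa':=\kappa-\chi$.

Let $\beta$ be a transversely positive basic $(1,1)$-form with $\p\bp\beta=0$. By the $\p\bp$-lemma, it is the $(1,1)$-part of a real basic form $\beta_0+d\eta$, with $\beta_0$ closed of type $(1,1)$ and $\eta$ basic. Then $\beta_0^2=\int_B(\beta_0+d\eta)^2\geq\int_B\beta^2>0$ and $\beta_0\cdot\chi>0$. Therefore $\int_B\kappa'\wedge\beta=\kappa'\cdot\beta_0>0$.

By the Hahn--Banach theorem, $\int_B\kappa'\wedge\cdot$ extends from $\ker\p\bp$ to a positive functional on real basic $(1,1)$-forms. On these forms $\im\p\bp$ has closed range, namely the kernel of $\int_B$. So the extension is $\kappa'+\im\p\bp\varphi$ for a continuous functional $\varphi$ on basic $4$-forms. Finally we compose with the map $\psi\mapsto-\im\iota_{\bar Z}\iota_Z\psi^\TT$ from test forms on $M$ to basic forms. It preserves positivity, commutes with $\p$ and $\bp$, and takes $\int_M\kappa'\wedge\cdot$ to $\int_B\kappa'\wedge\cdot$. This gives the inequality of currents on $M$.
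\end{proof}

\section{Connection forms along the flow}\label{sec:forms}

\subsection{Evolution equations}
We identify a matrix $\sigma_{i\bar j}$ with the form $\im\sigma_{i\bar j}dz^i\wedge d\bar z^j$, and in particular $g$ with $\omega$. We write $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $\Box=\p_t-\Delta$, and denote by $\Ric$ the Chern--Ricci form. The Chern torsion and its trace are $T_{ij\bar k}=\p_ig_{j\bar k}-\p_jg_{i\bar k}$ and $\vartheta_i=g^{j\bar k}T_{ij\bar k}$. For a $(1,0)$-form $\alpha$, let $\nabla\alpha$ be the $(1,0)$-part of its Chern derivative, and set
\[
(B\alpha)_{i\bar j}=\p_{\bar j}\alpha_i,\qquad D\alpha=B\alpha+(B\alpha)^*,\qquad \dv\alpha=\tr_gB\alpha .
\]
The real Aeppli-exact forms are the $D\alpha$, and the real $d$-exact $(1,1)$-forms are the $D\xi$ with $\p\xi=0$. Also, $D\p w=2\im\p\bp\re w$.

By \cite{ST10}, the pluriclosed flow is $\p_tg=-P$, where for pluriclosed metrics
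\begin{equation}\label{eq:P}
P=\Ric(g)+D\vartheta=S-Q .
\end{equation}
Here, in a unitary frame, $S_{i\bar j}=R_{k\bar ki\bar j}$ is the second Chern--Ricci curvature and $Q_{i\bar j}=T_{ik\bar p}\overline{T_{jk\bar p}}$. In such a frame we put
\[
(T\cdot\sigma)_i=T_{ik\bar p}\,\sigma_{p\bar k},\qquad (E\alpha)_{p\bar k}=\overline{T_{ik\bar p}}\,\alpha_i ,
\]
so that $\langle T\cdot\sigma,\alpha\rangle=\langle\sigma,E\alpha\rangle$ and $|E\alpha|^2=Q_{j\bar i}\alpha_i\bar\alpha_j$. Finally, we define
\begin{equation}\label{eq:L}
(\LL\alpha)_i:=g^{j\bar k}\p_{\bar k}(\p_j\alpha_i-\p_i\alpha_j)+\p_i\dv\alpha=\nabla_k\nabla_{\bar k}\alpha_i-(T\cdot B\alpha)_i .
\end{equation}
Both expressions equal $g^{j\bar k}(\p_j\p_{\bar k}\alpha_i-\Gamma^p_{ij}\p_{\bar k}\alpha_p)$, where $\Gamma_{ij}^p=g^{p\bar l}\p_ig_{j\bar l}$. Identities like the second one below go back to Streets \cite{S16}.

\begin{lem}\label{lem:ident}
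\begin{enumerate}
\item If a metric varies by $\dot g=D\alpha+\sigma$ with $d\sigma=0$, then $\dot\vartheta=-\LL\alpha-T\cdot\dot g+\p\dv\alpha$.
\item Along the flow, any locally defined family of $(1,0)$-forms $\alpha$ satisfies
\[
\Box|\alpha|^2=-|\nabla\alpha|^2-|B\alpha+E\alpha|^2+2\re\langle\p_t\alpha-\LL\alpha,\alpha\rangle .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we have $\dot T_{ij\bar k}=\p_{\bar k}(\p_i\alpha_j-\p_j\alpha_i)$, and the variation of $g^{j\bar k}$ contributes $-T\cdot\dot g$.

For (2), the commutation rule $\nabla_{\bar k}\nabla_k\alpha_i=\nabla_k\nabla_{\bar k}\alpha_i+S_{i\bar p}\alpha_p$ and \eqref{eq:P} give
\begin{align*}
\Delta|\alpha|^2&=2\re\langle\nabla_k\nabla_{\bar k}\alpha,\alpha\rangle+S_{j\bar i}\alpha_i\bar\alpha_j+|\nabla\alpha|^2+|B\alpha|^2,\\
\p_t|\alpha|^2&=2\re\langle\p_t\alpha,\alpha\rangle+S_{j\bar i}\alpha_i\bar\alpha_j-|E\alpha|^2 .
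\end{align*}
Subtract and use the second expression in \eqref{eq:L}.
\end{proof}

From now on, $g(t)$ is a solution on a compact manifold with maximal interval $[0,t_*)$, and $h$ is a fixed Hermitian metric. The next estimate is modelled on the monotonicity of the generalized scalar curvature in \cite{S23}. What matters for us is that it holds for every representative of the de Rham class, so that curvature forms of a torus foliation can be added freely.

\begin{prop}\label{prop:pot}
Let $\sigma$ be a closed real $(1,1)$-form representing $-2\pi c_1(M)$ in $H^2(M,\R)$, and let $\Box u=\tr_g\sigma$ with $u(0)=0$. Then there are $(1,0)$-forms $V(t)$ such that
\[
P=DV-\sigma-\im\p\bp u\qquad\text{and}\qquad\p_tu+|V|^2\leq C\quad\text{on }M\times[0,t_*).
\]
\end{prop}

\begin{proof}
Write $\Ric(h)=-\sigma+D\xi$ with $\p\xi=0$, and let $L=\log(\det g/\det h)$. Solve the linear equation $\Box w=-\dv(\vartheta+\xi)$ for a complex function $w$ with $w(0)=L(0)/2$. Put
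\[
V=\vartheta+\xi-\p w,\qquad u=L-2\re w,\qquad\sigma_u=\sigma+\im\p\bp u .
\]
Then $\p_tw=-\dv V$, and $P=DV-\sigma_u$ by \eqref{eq:P}. Hence $\p_tu=-\tr_gP+\tr_gDV=\tr_g\sigma_u$, so $u$ is the function in the statement. Differentiating in time,
\[
\Box\,\p_tu=\langle P,\sigma_u\rangle=2\re\langle P,BV\rangle-|P|^2 .
\]
Lemma \ref{lem:ident}(1), with $\dot g=-DV+\sigma_u$, gives $\p_tV=\LL V+T\cdot P$. By Lemma \ref{lem:ident}(2),
\[
\Box\left(\p_tu+|V|^2\right)=-|\nabla V|^2-|P-BV-EV|^2\leq0 ,
\]
and the maximum principle applies.
\end{proof}

\begin{cor}\label{cor:pot}
Suppose that $c_1(M)=0$ in $H^2(M,\R)$ and that $t_*<\infty$.
\begin{enumerate}
\item We have $\p_tg=-DV$ with $|V|_g$ bounded on $M\times[0,t_*)$.
\item For every $\p$-closed $(1,0)$-form $\xi$ there are complex functions $w(t)$ such that $|w|$ and $|\xi+\p w|_g$ are bounded on $M\times[0,t_*)$.
\end{enumerate}
\end{cor}

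\begin{proof}
For (1), take $\sigma=0$. For (2), solve $\Box w=\dv\xi$ with $w(0)=0$. The form $\zeta=\xi+\p w$ is $\p$-closed, so $\p_t\zeta=\p\dv\zeta=\LL\zeta$. It is bounded by Lemma \ref{lem:ident}(2). For $c\in\C$, the potential of $\sigma=D(c\xi)$ is $u=2\re(cw)$. Taking $c=\pm1,\pm\sqrt{-1}$ in Proposition \ref{prop:pot} bounds $|\p_tw|$.
\end{proof}

\subsection{Torus bundles}
We need the following consequence of the known regularity theory.

\begin{theo}[\cite{S16,JS,GJS}]\label{th:reg}
Let $\Box U=\tr_gh$ with $U(0)=0$. There is a constant $C$ such that
\[
e^{-C(U+1)}h\leq g\leq e^{C(U+1)}h\quad\text{on }M\times[0,t_*).
\]
If $t_*<\infty$, then $U$ is unbounded.
\end{theo}

Indeed, by \cite{GJS} there is a fixed holomorphic bundle, containing the holomorphic cotangent bundle, with Hermitian metrics $G(t)$ which restrict to $g(t)^{-1}$ and solve the Hermitian--Yang--Mills flow with respect to $g(t)$. The Schwarz lemma for that flow gives $\Box\log\tr\big((G_0^{-1}G)^{\pm1}\big)\leq C\tr_gh$, and the inequalities follow from the maximum principle. If $U$ is bounded, then $G$ is uniformly equivalent to $G_0$, and the higher order estimates of \cite{JS,GJS} extend the solution. See also \cite[Theorem 4.1]{S20}.

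\begin{theo}\label{th:bundle}
Suppose that $M$ has a torus foliation and that $-2\pi c_1(M)\in H^2(M,\R)$ contains a transverse K\"ahler form $\chi$. Then every solution of the pluriclosed flow on $M$ is immortal.
\end{theo}

\begin{proof}
Take $h$ invariant. In holomorphic coordinates in which the $Z_a$ are coordinate fields, the coefficients of $h$ depend only on the transverse variables. So its Chern curvature, as a $2$-form, is horizontal, and $|g^{k\bar l}R^h_{k\bar l}|_h\leq C\tr_g\chi$.

At a given point choose a holomorphic coframe $\alpha^a$ with $h_{a\bar b}=\delta_{ab}$ and $dh_{a\bar b}=0$ there. We have $\tr_gh=h_{a\bar b}\langle\alpha^a,\alpha^b\rangle$ and $\LL\alpha^a=0$. At that point, Lemma \ref{lem:ident}(2) and the Cauchy--Schwarz inequality give
\[
\Box\tr_gh\leq-\sum|\nabla\alpha^a|^2+C\tr_g\chi\,\tr_gh,\qquad|\p\tr_gh|^2\leq\tr_gh\sum|\nabla\alpha^a|^2 .
\]
Hence $\Box\log\tr_gh\leq C\tr_g\chi$. With $u$ as in Proposition \ref{prop:pot} for $\sigma=\chi$, we obtain $\log\tr_gh\leq C(u+1)\leq C'(t+1)$. So $U$ is bounded on finite intervals, and $t_*=\infty$.
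\end{proof}

\begin{ex}\label{ex:bundle}
For a principal torus bundle $\pi\colon M\to N$ we have $c_1(M)=\pi^*c_1(N)$, and the characteristic classes pull back to zero. This gives the statement in the introduction. The hypothesis holds if $K_N$ is ample. It also holds if some combination of the characteristic classes is K\"ahler, as for the Tits fibrations studied in \cite{Ba}.

For instance, let $N$ be any projective surface of Picard number at least two. Take an ample class $F_1$ and a non-torsion integral $(1,1)$-class $F_2$ orthogonal to it, and let $s>0$ satisfy $F_1^2+s^2F_2^2=0$. As in \cite{GGP}, the associated $2$-torus bundle has a complex structure with curvature proportional to $F_1+\im sF_2$. Relation \eqref{eq:quad} holds, so $M$ has pluriclosed metrics, and their flows are immortal.
\end{ex}

\section{Long-time existence on threefolds}\label{sec:exist}

Until the statement of Theorem \ref{th:exist} we assume that $c_1(M)=0$ in $H^2(M,\R)$ and that $t_*<\infty$.

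\subsection{The current of a singularity}
We view a positive current $\Theta$ of bidimension $(1,1)$ as a functional on $(1,1)$-forms, and write $\|\alpha\|^2=\Theta(\im\alpha\wedge\bar\alpha)$ for a $(1,0)$-form $\alpha$.

\begin{defi}
Let $f\colon N\to M$ be a holomorphic map from a compact complex manifold. A positive current $\Theta$ of bidimension $(1,1)$ on $N$ is {\em collapsing} if:
\begin{itemize}
\item[(C1)] $\Theta(\im\p\bp\varphi)=0$ for all smooth functions $\varphi$;
\item[(C2)] there is $C$ such that $|\Theta(B\alpha)|\leq C\|\alpha\|$ for all smooth $(1,0)$-forms $\alpha$;
\item[(C3)] $\Theta(f^*g(s))\to0$ as $s\to t_*$.
\end{itemize}
When $N=M$, the map $f$ is the identity.
\end{defi}

If $\Theta$ is closed, then $\Theta(f^*g(s))$ is constant by Corollary \ref{cor:pot}(1). Hence
\begin{equation}\label{eq:closed}
\Theta\text{ collapsing and closed}\quad\Longrightarrow\quad\Theta(f^*\omega_0)=0 .
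\end{equation}
The following construction resembles that of harmonic currents of laminations \cite{FS}. Property (C2) comes from an entropy estimate in the style of Nash \cite{Na}.

\begin{prop}\label{prop:current}
There is a non-zero collapsing current on $M$.
\end{prop}

\begin{proof}
By Theorem \ref{th:reg} there is a sequence of points $(x,t)$ with $t\to t_*$ and
\[
m:=U(x,t)=\max_{M\times[0,t]}U\to\infty .
\]
The constants below do not depend on the point. On $M\times[0,t]$ we have $\Lambda^{-1}h\leq g\leq\Lambda h$, with $\Lambda=e^{Cm}$.

Let $\nu_s=K\,dV_{g(s)}$, for $0\leq s<t$, be the conjugate heat kernel at $(x,t)$. These are probability measures with smooth positive density, they tend to $\delta_x$ as $s\to t$, and $\frac{d}{ds}\int\varphi\,d\nu_s=\int\Box\varphi\,d\nu_s$. In particular $\int_0^t\!\int\tr_gh\,d\nu_s\,ds=m$. Tracing \eqref{eq:P} gives $\Box L=|T|^2-\tr_g\Ric(h)$, and $|L|\leq Cm$. Therefore
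\begin{equation}\label{eq:torsion}
\int_0^t\!\!\int|\vartheta|^2\,d\nu_s\,ds\leq n\int_0^t\!\!\int|T|^2\,d\nu_s\,ds\leq Cm .
\end{equation}
Since $\p_{\bar j}(g^{i\bar j}\det g)=g^{i\bar j}\,\overline{\vartheta_j}\det g$, integration by parts gives
\begin{equation}\label{eq:parts}
\int\dv\alpha\,d\nu_s=-\int\langle\alpha,\Xi\rangle\,d\nu_s,\qquad\Xi:=\vartheta+\p\log K .
\end{equation}

We next estimate $\Xi$. Put
\[
H(s)=\int\log K\,d\nu_s,\qquad I(s)=\int_0^s\Big(1+\int\big(|\Xi|^2+|\vartheta|^2\big)\,d\nu_{s'}\Big)ds' .
\]
As $\nu_s$ has mass one, $\int\p_s\log K\,d\nu_s=\int\tr_gP\,d\nu_s=2\re\int\dv V\,d\nu_s$. Using \eqref{eq:parts},
\[
H'=\int\big(|\Xi|^2-\re\langle\vartheta+2V,\Xi\rangle\big)\,d\nu_s\geq\int\big(\tfrac12|\Xi|^2-|\vartheta|^2-4|V|^2\big)\,d\nu_s .
\]
By Jensen's inequality, $H(0)\geq-\log\operatorname{Vol}(g(0))$. Together with \eqref{eq:torsion} and the bound on $V$, this gives $I\leq2H+Cm$. On the other hand, the Sobolev constant of $g(s)$ is at most a power of $\Lambda$. So, by Jensen's inequality again,
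\[
H\leq n\log\|\sqrt K\|^2_{L^{2n/(n-1)}}\leq n\log I'+Cm .
\]
Hence $I\leq2n\log I'+Cm$, which implies $(e^{-I/2n})'\leq-e^{-Cm}$. Integrating from $t':=t-\Lambda^{-1}$ to $t$, we find
\begin{equation}\label{eq:fisher}
I(t')\leq Cm .
\end{equation}

Consider the positive currents
\[
\Theta_m(\sigma)=\frac1m\int_0^{t'}\!\!\int\tr_{g(s)}\sigma\,d\nu_s\,ds .
\]
They satisfy $1-n/m\leq\Theta_m(h)\leq1$, so a subsequence converges weakly to some $\Theta$ with $\Theta(h)=1$. We have $|\Theta_m(\im\p\bp\varphi)|\leq2\max|\varphi|/m$, which gives (C1). Property (C2) follows from \eqref{eq:parts}, \eqref{eq:fisher} and the Cauchy--Schwarz inequality.

For (C3), define for $s\leq t'$
\[
y(s)=\frac{1+ns}{m}+\frac1m\int_s^{t'}\!\!\int\tr_{g(s')}g(s)\,d\nu_{s'}\,ds' .
\]
Since $|V(s)|_{g(s)}$ is bounded, $|V(s)|^2_{g(s')}\leq C\tr_{g(s')}g(s)$. By \eqref{eq:parts} and \eqref{eq:fisher},
\[
|y'(s)|=\frac1m\Big|\int_s^{t'}\!\!\int\tr_{g(s')}DV(s)\,d\nu_{s'}\,ds'\Big|\leq C\sqrt{y(s)} .
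\]
Thus $\sqrt{y(s)}\leq\sqrt{(1+nt')/m}+C(t'-s)$. For fixed $s<t_*$, the difference $\Theta_m(g(s))-y(s)$ is $O(1/m)$. We conclude that $\Theta(g(s))\leq C(t_*-s)^2$.
\end{proof}

The bounded potentials of Corollary \ref{cor:pot} restrict collapsing currents as follows. We omit $f^*$ from the notation.

\begin{lem}\label{lem:vanish}
Let $\Theta$ be a collapsing current on $N$, and let $\xi$ be a $\p$-closed $(1,0)$-form on $M$.
\begin{enumerate}
\item Let $A\subset N$ be a proper analytic subset, possibly empty, and let $\varphi$ be a smooth real function on $N\setminus A$ tending to $-\infty$ at $A$. Suppose that $D\xi+\im\p\bp\varphi\geq\sigma_1-\sigma_2$ on $N\setminus A$, where $\sigma_1,\sigma_2\geq0$ are smooth forms on $N$. Then $\Theta(1_{N\setminus A}\,\sigma_1)\leq\Theta(\sigma_2)$.
\item Let $\xi'=\xi+\p\varphi$ for a smooth complex function $\varphi$ on $N$. If $\Theta(vB\xi')=0$ for all smooth functions $v$, then $\|\xi'\|=0$.
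\end{enumerate}
\end{lem}

\begin{proof}
Let $w=w(s)$ be as in Corollary \ref{cor:pot}(2), and let $\zeta=\xi+\p w$. The functions $w$ are uniformly bounded, and $\|\zeta\|^2\leq C\,\Theta(g(s))\to0$ as $s\to t_*$.

(1) Put $\psi=\varphi-2\re w$. Let $G$ be a smooth convex function with $G'=0$ on $(-\infty,-j-1]$ and $G'=1$ on $[-j,\infty)$. Then $G(\psi)$ is smooth on $N$, and
\[
\im\p\bp G(\psi)=G'\big(D\xi+\im\p\bp\varphi\big)-D(G'\zeta)+\im G''\Big((\p\psi+\zeta)\wedge\overline{(\p\psi+\zeta)}-\zeta\wedge\bar\zeta\Big).
\]
By (C1) and (C2), $\Theta(G'(\psi)\sigma_1)\leq\Theta(\sigma_2)+C\|\zeta\|+C\|\zeta\|^2$. We have $G'(\psi)=1$ where $\varphi\geq-j+2\sup|w|$. Let $s\to t_*$, and then $j\to\infty$.

(2) Put $v=w-\varphi$, so that $\zeta=\xi'+\p v$. Applying (C1) to $|v|^2$ and using the hypothesis,
\[
\|\p v\|^2+\|\p\bar v\|^2=-2\re\Theta(\bar vB\zeta)\leq2|\Theta(B(\bar v\zeta))|+2\|\zeta\|\,\|\p v\|\leq C\|\zeta\|+2\|\zeta\|\,\|\p v\| .
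\]
So $\|\p v\|\to0$, and $\|\xi'\|\leq\|\zeta\|+\|\p v\|\to0$.
\end{proof}

\subsection{Excluding the current}
Assume in addition that $M$ is a threefold with a torus foliation of rank one, a connection $\theta$ of type $(1,1)$ and a transverse K\"ahler form $\chi$. For a collapsing current $\Theta$ on $M$ we have
\begin{equation}\label{eq:horizontal}
\Theta(\chi)=0\quad\Longrightarrow\quad\Theta=0 .
\end{equation}
Indeed, $B\theta$ is basic, hence dominated by $\chi$. So Lemma \ref{lem:vanish}(2) gives $\|\theta\|=0$, while $\chi+\im\theta\wedge\bar\theta$ is a metric.

\begin{lem}\label{lem:subvar}
A collapsing current $\Theta$ on $M$ has no mass on proper $\TT$-invariant analytic subsets.
\end{lem}

\begin{proof}
{\em Step 1: restriction to an analytic set.} Let $A\neq\emptyset$ be a proper analytic subset. By \cite[Lemma 2.1]{DP}, there is a function $\varphi\leq-1$ with $\im\p\bp\varphi\geq-Ch$ of the form $\log\sum\eta_k^2|p_{kl}|^2$. Here the $p_{kl}$ are local generators of the ideal of $A$, and the $\eta_k$ are cut-off functions with no common zero. Apply (C1) to $G(\varphi)$, where $G$ is convex, constant near $-\infty$, with $G'\leq1$, and with $G''\geq1/(2j)$ on $[-2j,-j]$. This gives
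\begin{equation}\label{eq:energy}
\Theta\big(1_{\{-2j\leq\varphi\leq-j\}}\im\p\varphi\wedge\bp\varphi\big)\leq Cj .
\end{equation}
Fix a smooth $\rho\colon\R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\rho_j=\rho(\varphi/j)$. These functions vanish near $A$ and tend to $1$ off $A$, and $\|\p\rho_j\|\to0$ by \eqref{eq:energy}. Hence
\[
(1_A\Theta)(B\alpha)=\lim_j\Theta\big(B((1-\rho_j)\alpha)\big),
\]
which proves (C2) for $1_A\Theta$. When $\alpha=\p v$, the right side is $\lim\Theta(B(v\,\p\rho_j))=0$, by (C1) and (C2). So $1_A\Theta$ is collapsing.

Let $p$ be a local holomorphic function vanishing on $A$, and $\eta$ a cut-off function. Property (C1) for $1_A\Theta$, applied to $\eta^2|p|^2$, shows that $\eta\,dp$ has norm zero for this current. Therefore, along the regular part of $A$, the current $1_A\Theta$ depends only on the restriction of test forms to $A$.

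{\em Step 2: curves.} Locally, an invariant analytic set is the product of an analytic set in a transversal with a disc in a leaf. In particular it has no isolated points, and an invariant curve $A$ is a finite disjoint union of smooth compact leaves. Then $(1_A\Theta)(\chi)=0$ by Step 1, and $1_A\Theta=0$ by \eqref{eq:horizontal}.

{\em Step 3: lifting to a smooth surface.} It remains to treat an irreducible invariant surface $Y$. By the local product structure, its normalization $f\colon N\to Y$ is smooth, and its singular set $\Sigma$ is empty or an invariant curve. By Steps 1 and 2, $1_Y\Theta$ is the image of a positive current $\Theta'$ on $N\setminus f^{-1}(\Sigma)$.

We claim that $\Theta'$ has finite mass on $N$. Let $\varphi$ and $\rho_j$ be as in Step 1 for $A=\Sigma$. Near a point over $\Sigma$ take coordinates $(z,y)$ on $N$ with $Z=\p_y$ and $f^{-1}(\Sigma)=\{z=0\}$. Then $f^*\varphi=l\log|z|^2$ plus a smooth function, for some $l\geq1$. It follows that near $z=0$
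\[
\im dz\wedge d\bar z\leq C\varphi^{-2}\im\p\varphi\wedge\bp\varphi+C\im\theta\wedge\bar\theta .
\]
The right side has finite mass, as one sees by summing \eqref{eq:energy} over dyadic $j$.

Extend $\Theta'$ by zero to $N$. For a smooth form $\alpha$ on $N$, the form $\rho_j\alpha$ is the pull-back of a smooth form on $M$, and $\Theta'(B\alpha)=\lim\Theta'(B(\rho_j\alpha))$. As in Step 1, it follows that $\Theta'$ is collapsing on $N$.

{\em Step 4: the surface.} The torus foliation lifts to $N$, where it has codimension one. An invariant metric gives a transverse K\"ahler form $\chi_N$. By basic Hodge theory, there is a basic function $\phi$ such that $\theta'=\theta+\p\phi$ satisfies $B\theta'=c\chi_N$ for some $c\in\C$.

Suppose that $c\neq0$. Then $D(\bar c\theta)+2\im\p\bp\re(\bar c\phi)=2|c|^2\chi_N$, so $\Theta'(\chi_N)=0$ by Lemma \ref{lem:vanish}(1). Part (2) of the lemma gives $\|\theta'\|=0$, and thus $\Theta'=0$.

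Suppose that $c=0$. Then $\theta'$ is a closed holomorphic $1$-form without zeros, and $\|\theta'\|=0$ by Lemma \ref{lem:vanish}(2). Hence $\Theta'=\mu\,\im\theta'\wedge\bar\theta'$ for a nonnegative generalized function $\mu$. In coordinates $(z,y)$ with $Z=\p_y$ and $\theta'=dy$, property (C1) says that $\p_z\p_{\bar z}\mu=0$. Let $\mu_\varepsilon$ be the convolution of $\mu$ with an approximate identity along the complex flow of $Z$. Every power of the Laplacian applied to $\mu_\varepsilon$ is a measure, so $\mu_\varepsilon$ is smooth. By Stokes' theorem,
\[
\int_N\im\p\mu_\varepsilon\wedge\bp\mu_\varepsilon\wedge\im\theta'\wedge\bar\theta'=-\int_N\mu_\varepsilon\,\im\p\bp\mu_\varepsilon\wedge\im\theta'\wedge\bar\theta'=0 .
\]
So $\p_z\mu_\varepsilon=0$, and in the limit $\Theta'$ is closed. By \eqref{eq:closed}, $1_Y\Theta=0$.
\end{proof}

\begin{theo}\label{th:exist}
Let $M$ be a compact complex threefold with even $b_1$ and $c_1(M)=0$ in $H^2(M,\R)$, admitting no K\"ahler metric. Suppose that it has a torus foliation of rank one, with a connection of type $(1,1)$ and a transverse K\"ahler form. Then every solution of the pluriclosed flow on $M$ is immortal.
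\end{theo}

\begin{proof}
Suppose that $t_*<\infty$, and let $\Theta\neq0$ be given by Proposition \ref{prop:current}. The form $\kappa$ of Corollary \ref{cor:big} is $D(c\theta)$ for some $c\in\C$. Let $R=\kappa+\im\p\bp\varphi\geq\chi$. By Siu's theorem, the set where $R$ has positive Lelong number is a countable union of proper analytic subsets. They are invariant because $R$ is, so $\Theta$ has no mass there by Lemma \ref{lem:subvar}.

We now use Demailly's regularization theorem \cite[Proposition 3.7]{De}. For each $\varepsilon>0$ it gives a function $\varphi_\varepsilon$ with logarithmic poles along an analytic set $A_\varepsilon$, smooth elsewhere, whose Lelong numbers do not exceed those of $R$, and such that
\[
D(c\theta)+\im\p\bp\varphi_\varepsilon\geq\chi-\varepsilon h .
\]
Thus $\Theta$ has no mass on $A_\varepsilon$, and Lemma \ref{lem:vanish}(1) gives $\Theta(\chi)\leq\varepsilon\Theta(h)$. So $\Theta(\chi)=0$, which contradicts \eqref{eq:horizontal}.
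\end{proof}

\section{Global stability}\label{sec:stab}

In this section $M$ is any compact complex manifold. We use a continuity method in the initial metric, as Tian and Zhu \cite{TZ} did for the K\"ahler--Ricci flow. It rests on the following contraction property of the linearized flow.

\begin{lem}\label{lem:contract}
Let $g_\lambda(t)$ be a smooth family of solutions with $\p_\lambda g_\lambda(0)=Da_0$. Then $\p_\lambda g_\lambda=Da$, where $a=a_\lambda(t)$ solves
\begin{equation}\label{eq:lin}
\p_ta=\LL a+T\cdot Da
\end{equation}
with $a(0)=a_0$. Every solution of \eqref{eq:lin} satisfies
\begin{equation}\label{eq:contract}
\Box|a|^2=-|\nabla a|^2-|(Ba)^*-Ea|^2\leq0 .
\end{equation}
If equality holds on $M$ at some time, then $W^i=g^{i\bar j}\bar a_j$ is a holomorphic vector field and $Da$ is the Lie derivative $L_{\re W}g$.
\end{lem}

\begin{proof}
Let $a$ solve the linear parabolic system \eqref{eq:lin}. By \eqref{eq:P} and Lemma \ref{lem:ident}(1), the variation of $-P$ in the direction $Da$ is
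\[
2\im\p\bp\re\dv a+D(\LL a+T\cdot Da-\p\dv a)=\p_t(Da).
\]
Since $\p\bp Da=0$, this is also the variation of $-S+Q$. So $Da$ and $\p_\lambda g$ solve the same linear parabolic system with the same initial value, and they coincide. Lemma \ref{lem:ident}(2) gives
\[
\Box|a|^2=-|\nabla a|^2-|Ba+Ea|^2+2\re\langle Ba+(Ba)^*,Ea\rangle,
\]
which is \eqref{eq:contract}.

In the equality case, $\nabla a=0$ says that $W$ is holomorphic, and $(Ba)^*=Ea$ says that $(Ba)_{k\bar p}=W^iT_{ik\bar p}$. Hence $(L_Wg)_{k\bar p}=W^iT_{ik\bar p}+\p_k(g_{i\bar p}W^i)=(Da)_{k\bar p}$. As $Da$ is real, also $L_{\bar W}g=Da$.
\end{proof}

Fix a Bismut Hermitian Einstein metric $\hat g$, and normalize the length of real vectors by $|\re W|=|W|$. Give a path $\Phi_\lambda$ in $\Aut_0(M)$ the length $\int\max_M|\p_\lambda\Phi_\lambda|_{\hat g}\,d\lambda$. This is a right-invariant Finsler metric on a Lie group, so its closed balls are compact. Therefore
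\[
\MM_\ell:=\{\Phi^*\hat g:\operatorname{dist}(\Phi,\mathrm{id})\leq\ell\}
\]
is a set of stationary solutions which is compact in the smooth topology.

\begin{lem}\label{lem:propag}
For each $\ell$ there are $\varepsilon_0,C_0>0$ such that the following hold for all $k\in\MM_\ell$.
\begin{enumerate}
\item Let $g$ be a solution with $|g-k|_k\leq\varepsilon_0$ on $M\times[s,t]$, and let $a$ solve \eqref{eq:lin} there with $|a|_g\leq\eta$. Then $|Da(t)|_k\leq C_0\eta\max\{1,(t-s)^{-1/2}\}$. If $t\geq s+1$, then every derivative of $g(t)$ and $a(t)$ is bounded in terms of $\ell$ and $\eta$.
\item Let $g_\lambda(t)$, for $\lambda\in[0,1]$ and $t\in[s,\infty)$, be a smooth family of solutions with $\p_\lambda g=Da$, where $a$ solves \eqref{eq:lin} and $|a|\leq\eta\leq\varepsilon_0/(8C_0)$. If $|g_0(t)-k|_k\leq\varepsilon_0/4$ for $t\geq s$, then
\[
|g_\lambda(t)-g_0(t)|_k\leq2C_0\eta\qquad\text{for all }\lambda\text{ and all }t\geq s+1 .
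\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use a Bernstein argument, as for the Ricci--DeTurck flow \cite{Si}. Let $\hat\nabla$ be the Chern connection of $k$. By \eqref{eq:P}, $\p_tg-g^{p\bar q}\hat\nabla_p\hat\nabla_{\bar q}g$ is a polynomial of degree two in $\hat\nabla g$, whose coefficients are smooth functions of $g$ and of the point. Put $u_0=|g-k|_k^2$ and $u_1=|\hat\nabla g|_k^2$. For small $\varepsilon_0$,
\[
\Box u_0\leq-cu_1+C,\qquad\Box u_1\leq-c|\hat\nabla^2g|^2+C(u_1^2+1),\qquad|\p u_0||\p u_1|\leq C\varepsilon_0u_1|\hat\nabla^2g| ,
\]
with $c,C>0$ independent of $\varepsilon_0$. Let $v=(u_0+b\varepsilon_0^2)u_1$. Choosing first $b$ large and then $\varepsilon_0$ small, we get $\Box v\leq-\frac c2u_1^2+C\leq-c'v^2+C$. Hence $u_1(t')\leq C+C/(t'-s)$ for $s<t'\leq t$.

Now rescale parabolically by $\min\{1,\sqrt{t-s}\}$. On cylinders of fixed size ending at time $t$, both $g$ and its spatial gradient are bounded. The interior Krylov--Safonov, $L^p$ and Schauder estimates then bound all derivatives of $g$. Applied to \eqref{eq:lin}, they bound those of $a$ by multiples of $\sup|a|$. Scaling back proves (1).

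(2) Fix $t_1>s+1$, and consider the trapezoids
\[
R_\mu=\{(\lambda,t):0\leq\lambda\leq\mu,\ s+\lambda\leq t\leq t_1\}.
\]
Let $\mu\in[0,1]$ be maximal such that $|g_\lambda(t)-k|_k\leq\varepsilon_0$ on $R_\mu$. For $(\lambda,t)\in R_\mu$ and $\lambda'<\lambda$, part (1) applies to $g_{\lambda'}$ on $[s+\lambda',t]$, an interval of length at least $\lambda-\lambda'$. Therefore
\[
|g_\lambda(t)-g_0(t)|_k\leq\int_0^\lambda\frac{C_0\eta}{\sqrt{\lambda-\lambda'}}\,d\lambda'\leq2C_0\eta\leq\frac{\varepsilon_0}4 .
\]
So $|g_\lambda(t)-k|_k\leq\varepsilon_0/2$ on $R_\mu$, and $\mu=1$ by continuity. Since $t_1$ is arbitrary, the estimate follows.
\end{proof}

\begin{theo}\label{th:conv}
Let $\hat\omega$ be a Bismut Hermitian Einstein metric on a compact complex manifold $M$. If all solutions of the pluriclosed flow in the Aeppli class of $\hat\omega$ are immortal, then each of them converges smoothly to $\Phi^*\hat\omega$ for some $\Phi\in\Aut_0(M)$.
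\end{theo}

\begin{proof}
Write the initial metric as $\hat g+Da_0$, and let $g_\lambda(t)$ be the solution starting at $\hat g+\lambda Da_0$, for $\lambda\in[0,1]$. By Lemma \ref{lem:contract}, there is $\ell>0$ such that $\p_\lambda g=Da$ with $|a_\lambda(t)|\leq\ell$ for all $\lambda$ and $t$. Take $\varepsilon_0$ and $C_0$ from Lemma \ref{lem:propag}, and put $\delta=\varepsilon_0/(8C_0\ell)$.

Call $\lambda$ {\em good} if $g_\lambda(t)$ converges smoothly to an element of $\MM_{\ell\lambda}$. The value $0$ is good. We show that if $\lambda_0$ is good, then so is $\lambda_1=\min\{1,\lambda_0+\delta\}$. This proves the theorem in finitely many steps.

Let $k=\Psi^*\hat g$ be the limit of $g_{\lambda_0}(t)$, with $\operatorname{dist}(\Psi,\mathrm{id})\leq\ell\lambda_0$. Reparametrize $[\lambda_0,\lambda_1]$ by $[0,1]$ and apply Lemma \ref{lem:propag}, with $s$ large. For large $t$, uniformly in $\lambda\in[\lambda_0,\lambda_1]$, the metric $g_\lambda(t)$ is $\varepsilon_0$-close to $k$, and all derivatives of $g_\lambda(t)$ and $a_\lambda(t)$ are bounded.

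{\em The limit points.} Let $W_\lambda(t)$ be the vector field dual to $a_\lambda(t)$, as in Lemma \ref{lem:contract}. Let $W'_\lambda(t)$ be its $L^2(\hat g)$-projection onto the holomorphic vector fields, and $Y_\lambda(t)=\re W'_\lambda(t)$. We claim that for each fixed $\lambda\in[\lambda_0,\lambda_1]$,
\begin{equation}\label{eq:limit}
W_\lambda-W'_\lambda\to0\quad\text{and}\quad Da_\lambda-L_{Y_\lambda}g_\lambda\to0\qquad\text{uniformly on $M$, as }t\to\infty .
\end{equation}
Indeed, any sequence of time translates of $(g_\lambda,a_\lambda)$ going to infinity has a subsequence converging smoothly to a solution $(g^\infty,a^\infty)$ on $M\times\R$. Since $\max_M|a_\lambda|$ is nonincreasing, $\max_M|a^\infty|$ is constant in time. By the strong maximum principle $|a^\infty|$ is constant, so equality holds in \eqref{eq:contract}. The claim follows from Lemma \ref{lem:contract}.

For fixed $t$, let $\Phi_\lambda\in\Aut_0(M)$ solve $\p_\lambda\Phi_\lambda=d\Phi_\lambda(Y_\lambda(t))$ with $\Phi_{\lambda_0}=\Psi$. These automorphisms stay in a compact set independent of large $t$, and
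\[
\p_\lambda\big((\Phi_\lambda)_*g_\lambda\big)=(\Phi_\lambda)_*(Da_\lambda-L_{Y_\lambda}g_\lambda).
\]
By \eqref{eq:limit} and dominated convergence, $g_\lambda(t)-\Phi_\lambda^*\hat g\to0$ as $t\to\infty$, uniformly in $\lambda$. The length of the path is $\int\max_M|Y_\lambda|_{\Phi_\lambda^*\hat g}\,d\lambda\leq\ell(\lambda_1-\lambda_0)+o(1)$. Hence there are times $t_j\to\infty$ such that $g_{\lambda_1}(t_j)$ converges smoothly to some $k'\in\MM_{\ell\lambda_1}$.

{\em Convergence.} Aeppli cohomology is finite-dimensional, so $D$ has closed range in the smooth topology. Thus $k'$ lies in the class of $\hat g$. By the open mapping theorem, $g_{\lambda_1}(t_j)=k'+Db_j$ with $b_j\to0$ smoothly. The solutions starting at $k'+\mu Db_j$, for $\mu\in[0,1]$, are immortal by hypothesis, and the one with $\mu=0$ is stationary. For large $j$, Lemmas \ref{lem:contract} and \ref{lem:propag}(2) give
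\[
|g_{\lambda_1}(t)-k'|_{k'}\leq C\max_M|b_j|\qquad\text{for all }t\geq t_j+1 .
\]
So $g_{\lambda_1}(t)\to k'$ uniformly, and smoothly by the bounds on the derivatives.
\end{proof}

\begin{theo}\label{th:main}
Let $M$ be a compact complex threefold with even first Betti number, and let $\hat\omega$ be a Bismut Hermitian Einstein metric on it. Then the pluriclosed flow is immortal for every pluriclosed initial metric $\omega_0$. If $\omega_0$ lies in the Aeppli class of $\hat\omega$, the flow converges smoothly to $\Phi^*\hat\omega$ for some $\Phi\in\Aut_0(M)$. If $b_1(M)=b_2(M)=0$, then for every $\omega_0$ it converges to a positive multiple of such a metric.
\end{theo}

\begin{proof}
We have $c_1(M)=0$ in de Rham cohomology, hence in Aeppli cohomology. Suppose that $M$ admits a K\"ahler metric. By \cite{S26}, the flow then exists as long as its Aeppli class contains a metric, so it is immortal. If $M$ admits no K\"ahler metric, the flow is immortal by Theorems \ref{th:ABLS} and \ref{th:exist}. In both cases Theorem \ref{th:conv} gives the convergence.

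If $b_1(M)=b_2(M)=0$, then $M$ is not K\"ahler. By Theorem \ref{th:aeppli}, the class of $\omega_0$ contains the metric $\frac{q(\omega_0)}{q(\hat\omega)}\,\hat\omega$, which is again Bismut Hermitian Einstein.
\end{proof}

In particular, each of the metrics on $S^3\times S^3$ constructed in \cite{ALL,PR} attracts all the pluriclosed metrics of its complex structure, up to scaling and automorphisms. Theorems \ref{th:bundle} and \ref{th:conv} also give the following statement in every dimension.

\begin{cor}
Let $M$ be a compact complex manifold with a torus foliation and a transverse K\"ahler form which is exact on $M$. Then every Bismut Hermitian Einstein metric on $M$ attracts its whole Aeppli class under the pluriclosed flow, up to automorphisms.
\end{cor}

\end{document}
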